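\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[arrow,matrix]{xy}
\usepackage{hyperref}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Spec}{Spec}
\newcommand\bC{{\mathbb C}}
\newcommand\bF{{\mathbb F}}
\newcommand\bG{{\mathbb G}}
\newcommand\bP{{\mathbb P}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\sA{{\mathcal A}}
\newcommand\sE{{\mathcal E}}
\newcommand\sK{{\mathcal K}}
\newcommand\sM{{\mathcal M}}
\newcommand\sO{{\mathcal O}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{fact}[thm]{Fact}
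\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\newtheorem{assnot}[thm]{Assumption / Notation}
\numberwithin{equation}{section}

\title{\'Etale endomorphisms of algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We determine the finite \'etale endomorphisms $f: X \to X$ of complex
  quasi-projective varieties, in every dimension and with no hypothesis on the
  Kodaira dimension or on the dynamics. Up to iteration, \'etale cover and
  shrinking, $f$ is a base change of an isogeny of a torus torsor over an
  abelian scheme. If $X$ is a projective manifold, uniruled or not, we obtain a
  biregular classification: the universal vector extension of an abelian scheme
  acts on a finite \'etale cover, and an iterate of $f$ is assembled from an
  isogeny and an automorphism.

  The minimal model program is not used. The proofs rest on the fact that the
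  part of the profinite fundamental group which is contracted by $f$ has no
  torsion, and is therefore linear.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Varieties that admit an endomorphism of degree at least two are rare, and it is
an old problem to list them. The problem falls into an \'etale and a ramified
half, see \cite{AKP}. The present paper solves the \'etale half, up to iteration
and finite covers, for complex varieties of any dimension. Ramified
endomorphisms are not treated, except for those that become \'etale on an
orbifold.

Earlier results require a restriction on the dimension or on the map. Projective
threefolds with $\kappa \geq 0$ were classified by Fujimoto and Nakayama
\cite{Fu02, FN07}. Uniruled threefolds were studied with the minimal model
program in \cite[Sect.~5]{AKP} and \cite{Fu18, MZ23}, and non-algebraic K\"ahler
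threefolds in \cite{HP11}. In higher dimensions, Nakayama and Zhang \cite{NZ09}
described birational building blocks of \'etale endomorphisms, assuming the
existence of good minimal models. Van Limbeek \cite{vL18} treated compact
K\"ahler manifolds when all iterates are Galois. For open varieties we refer to
the work on polarized endomorphisms in \cite{MZ19, MYY24}.

\subsection{Self-covers of arbitrary varieties}

A finite \'etale endomorphism will be called a \emph{self-cover}. Isogenies of
tori and of abelian schemes are examples, and so are the isogenies of torus
torsors over abelian schemes, cf.~Definition~\ref{def:isogeny}. Our first result
says that every self-cover is pulled back from one of these.

\begin{thm}[cf.~Section~\ref{sec:proofA}]\label{thm:A}
  Let $f$ be a self-cover of a complex quasi-projective variety $X$. After
  replacing $f$ by an iterate, there exist
  \begin{itemize}
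  \item a dense Zariski open set $X^\circ \subset X$ with $f^{-1}(X^\circ) =
    X^\circ$, a connected finite \'etale cover $X' \to X^\circ$, and a lift $f':
    X' \to X'$ of $f$,
  \item an abelian scheme $A \to S$, a torsor $P \to A$ under an algebraic
    torus, and an isogeny $g: P \to P$ over $S$,
  \item a dominant morphism $\pi: X' \to P$,
  \end{itemize}
  such that the following diagram is a fibered product.
  $$
  \xymatrix{ X' \ar[r]^{f'} \ar[d]_{\pi} & X' \ar[d]^{\pi} \\
    P \ar[r]_{g} & P }
  $$
  If $X$ is smooth and $f$ has a Zariski dense orbit, one can take $X^\circ = X$
  and let $S$ be a point.
\end{thm}

Thus $f'$ maps the fibers of $\pi$ isomorphically onto one another, and the
isogeny accounts for all of its degree. In dimension one, the self-covers of
orbifold structures on $\bP_1$ are the power maps, the Chebyshev maps and the
Latt\`es maps, \cite{DH93, Mil06}. The next statement extends this
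classification to all dimensions. By an orbifold we mean a connected, smooth,
separated Deligne--Mumford stack of finite type with trivial generic stabilizer
and quasi-projective coarse space.

\begin{cor}[cf.~Section~\ref{sec:orbifolds}]\label{cor:orbifold}
  Let $f: X \to X$ be one of the following.
  \begin{enumerate}
  \item A representable finite \'etale endomorphism of an orbifold.
  \item A finite endomorphism of a quasi-projective klt variety which is \'etale
    in codimension one.
  \end{enumerate}
  Then there exist a pair $(X',f')$ with a diagram as in Theorem~\ref{thm:A}, a
  number $k>0$, and a dominant, generically finite morphism $q: X' \to X$ with
  $q \circ f' = f^k \circ q$.
\end{cor}

\subsection{\'Etale endomorphisms of projective manifolds}

For projective manifolds no shrinking is necessary, and the morphism $\pi$ can be
described completely. Recall from \cite{MM74} that an abelian scheme $A \to S$
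has a universal vector extension
$$
0 \to U \to E \to A \to 0,
$$
where $U$ is a vector bundle over $S$. Every endomorphism $\psi$ of $A$ lifts
uniquely to an endomorphism $\psi_E$ of $E$.

\begin{thm}[cf.~Section~\ref{sec:projective}]\label{thm:B}
  Let $f$ be an \'etale endomorphism of a complex projective manifold $X$. After
  replacing $f$ by an iterate and $X$ by a finite \'etale cover to which this
  iterate lifts, there exist
  \begin{itemize}
  \item an abelian scheme $A$ over a normal projective variety $S$, not
    isotrivial on any curve of $S$, and an isogeny $\psi: A \to A$ over $S$,
  \item a projective manifold $Z$, a surjection $Z \to S$, and an action of $U$
    on $Z$ over $S$,
  \item an automorphism $h$ of $Z$ over $S$ with $h(u \cdot z) = \psi_E(u) \cdot
    h(z)$,
  \end{itemize}
  such that
  \begin{equation}\label{eq:normalform}
    X \cong (E \times_S Z)/U \quad \text{and} \quad
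    f[e,z] = [\psi_E(e),\, h(z)].
  \end{equation}
  Conversely, for any such data, \eqref{eq:normalform} defines an \'etale
  endomorphism of degree $\deg \psi$ of a smooth complete variety.
\end{thm}

The action of $U$ is what distinguishes the uniruled case. Because of it, $X$
need not be fibered by abelian varieties, cf.~Example~\ref{ex:atiyah}. The
following consequences are derived in Section~\ref{sec:examples}.

\begin{cor}\label{cor:deform}
  If a projective manifold $X$ has an \'etale endomorphism of degree at least
  two, then a finite \'etale cover of $X$ is a deformation of an abelian scheme
  of positive relative dimension over a projective manifold. If $X$ is not
  uniruled, the cover is itself such an abelian scheme.
\end{cor}

\begin{cor}\label{cor:threefolds}
  If a uniruled projective threefold has an \'etale endomorphism of degree at
  least two, then it has a finite \'etale cover of one of the following types.
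  \begin{enumerate}
  \item A bundle $\bP(\sE)$ over an abelian surface, where $\sE$ is an extension
    of $\sO$ by $\sO$.
  \item A locally trivial bundle over an elliptic curve, whose fiber is a
    uniruled surface and whose structure group is $\bG_a$, possibly acting
    trivially.
  \end{enumerate}
\end{cor}

\subsection{The fundamental group of a self-cover}

A self-cover embeds the profinite fundamental group into itself. By a theorem of
Reid \cite{Rei14}, the elements that are contracted by this embedding form a
normal subgroup $N$ which carries the whole degree. By a theorem of Gl\"ockner
and Willis \cite{GW10}, $N$ is built from a torsion group and from $p$-adic
unipotent groups. These two results were applied to self-embeddings of groups in
\cite{vL21, HLvL21}.

The torsion part is the obstacle, because there is no reason for it to be seen
by linear representations in characteristic zero. We show in
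Proposition~\ref{prop:torsionfree} that it vanishes. The group $N$ is then
detected by a complex linear representation. On the other hand, an iterate of
$f$ preserves every fiber of Campana's core, and linear representations of these
fibers are known to be nearly nilpotent. The spaces $P$ and $A$ are constructed
from the resulting nilpotent quotients.

For Theorem~\ref{thm:B} we only need Campana's result \cite{Cam04} on linear
representations. For Theorem~\ref{thm:A} we need its recent extension to open
varieties, \cite{CDY, CDHP26}. We do not use the abelianity theorem for special
compact manifolds announced in \cite{OAI26b}, whose analogue for open varieties
is a conjecture, \cite[Sect.~2.3]{CDHP26}.

\section{Notation and general facts}

We work over $\bC$, and varieties are irreducible. Unless stated otherwise, the
following is in force.

\begin{assnot}\label{ass:main}
  Let $X$ be a smooth quasi-projective variety of dimension $n$, and $f: X \to
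  X$ a self-cover of degree $d$. An \emph{equivariant cover} is a connected
  finite \'etale cover $X' \to X$ together with a lift $f': X' \to X'$ of $f$.
  The lift is again a self-cover of degree $d$.
\end{assnot}

\subsection{Isogenies}

\begin{defn}\label{def:isogeny}
  Let $A \to S$ be an abelian scheme and $P \to A$ a torsor under a torus $T$.
  An \emph{isogeny of $P$ over $S$} is a morphism $g: P \to P$ which is
  equivariant for an isogeny $g_T$ of $T$, and which covers the composition of
  an isogeny of $A$ over $S$ with a translation.
\end{defn}

Such a morphism is finite and \'etale. The characteristic polynomial of an
injective endomorphism $\psi$ of a lattice factors as $\chi_1 \chi_2$, where the
roots of $\chi_1$ are algebraic units and no root of $\chi_2$ is a unit. The
kernel of $\chi_1(\psi)$ is the largest sublattice that $\psi$ maps onto itself.
We call $\psi$ \emph{unit-free} if $\chi_1 = 1$. An isogeny of a semi-abelian
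variety is unit-free if its action on $H_1(\,\cdot\,,\bZ)$ is.

\begin{lem}\label{lem:dense}
  An isogeny $\psi$ of a semi-abelian variety $B$ is unit-free if and only if
  the group $\sK = \bigcup_k \ker \psi^k$ is Zariski dense in $B$.
\end{lem}
\begin{proof}
  The closure $B'$ of $\sK$ is a subgroup with $\psi^{-1}(B') = B'$, so $\psi$
  induces an automorphism of $B/B'$. If $\psi$ is unit-free, this forces $B' =
  B$. If not, then $\psi$ induces an automorphism of the non-zero quotient
  $B/\chi_1(\psi)(B)$, and $\sK$ maps to zero there.
\end{proof}

\subsection{Special varieties and the core}

Choose a smooth projective compactification $\bar X$ whose boundary $\Delta$ has
simple normal crossings. Let $c: X \dasharrow C$ be a dominant rational map with
irreducible general fibers, and $p = \dim C$. Write $R_m(c)$ for the
finite-dimensional space of rational $m$-canonical forms on $C$ that pull back
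to sections of $\Omega^p_{\bar X}(\log \Delta)^{\otimes m}$. The map $c$ is
\emph{of general type} if $p>0$ and the saturation of $c^*K_C$ in $\Omega^p_{\bar
  X}(\log \Delta)$ has Kodaira dimension $p$. Equivalently, $R_m(c)$ defines a
birational map on $C$ for some $m$. The variety $X$ is \emph{special} if it has
no map of general type.

\begin{fact}[Campana, \protect{\cite[Sects.~2--5]{Cam04},
    \cite[Sects.~9--10]{Cam11}}]\label{fact:core}
  There exists an almost holomorphic fibration $c: \bar X \dasharrow C$, the
  \emph{core}, with the following properties. Its very general fibers,
  intersected with $X$, are special. Either $C$ is a point or $c$ is of general
  type. Every map of general type factors through $c$. Moreover, connected
  finite \'etale covers of special varieties are special.
\end{fact}

\begin{fact}\label{fact:linear}
  Let $F$ be a special smooth quasi-projective variety, and let $\rho$ be a
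  finite-dimensional complex representation of $\pi_1(F)$.
  \begin{enumerate}
  \item If $F$ is projective, the image of $\rho$ is virtually abelian,
    \cite[Thm.~7.8]{Cam04}.
  \item In general, the image of $\rho$ is virtually nilpotent of class at most
    two, \cite[Thm.~B]{CDHP26}. Nilpotency is due to \cite{CDY}, and an
    independent proof is given in \cite{OAI26a}.
  \item The quasi-Albanese map of $F$ is dominant, see \cite{CDY} and
    \cite[Sect.~2.3]{CDHP26}.
  \end{enumerate}
\end{fact}

For compact manifolds, the next proposition goes back to Amerik and Campana
\cite{AC08}. We include the argument for open varieties.

\begin{prop}\label{prop:core}
  After replacing $f$ by an iterate, there exist dense open sets $C^\circ
  \subset C$ and $X^\circ = X \cap c^{-1}(C^\circ)$ with the following
  properties. The morphism $X^\circ \to C^\circ$ is a smooth topological fiber
  bundle with connected fibers, $f^{-1}(X^\circ) = X^\circ$, and $f$ restricts
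  to a self-cover of degree $d$ of every fiber.
\end{prop}
\begin{proof}
  We may assume that $C$ is not a point. Logarithmic forms pull back to
  logarithmic forms, so the Stein factorization of $c \circ f$ is of general
  type. Hence $c \circ f = u \circ c$ for a dominant map $u: C \dasharrow C$.
  Choose $m$ such that $R := R_m(c)$ defines a birational map. The map $u^*: R
  \to R$ is injective, hence bijective. Thus $u$ acts as a linear automorphism
  on the image of $C$ in $\bP(R)$, and lifts to an automorphism of an
  equivariant resolution $\tilde C$ of this image.

  The complement $W \subset \tilde C$ of the poles of the forms in $R$ is
  $u$-invariant. A form in $R$ has a pole of order at most $m$ along any prime
  divisor on any model of $C$. Otherwise its pull-back would fail to be
  logarithmic along a divisor of some model of $X$ that dominates the given one.
  So $W$ is of logarithmic general type, and $\Aut(W)$ is finite by
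  \cite[Thm.~11.12]{Iit82}. After iterating, $c \circ f = c$.

  Choose $C^\circ$ such that $c$ is a proper morphism over $C^\circ$, and such
  that $X^\circ \to C^\circ$ is a smooth fiber bundle. The identity $c \circ f =
  c$ holds on a dense open set. By properness and continuity, $x \in X^\circ$ if
  and only if $f(x) \in X^\circ$, and then $c(f(x)) = c(x)$.
\end{proof}

\part*{The fundamental group of a self-cover}

\section{The contraction subgroup}\label{sec:contraction}

\begin{notation}\label{not:G}
  Fix $x \in X$ and a path from $f(x)$ to $x$. Then $f$ induces an injective
  endomorphism $\varphi$ of $\Gamma = \pi_1(X,x)$ whose image has index $d$. The
  same is true for the profinite completion $G$ of $\Gamma$. For an open
  subgroup $W \subset G$, let $X_W \to X$ be the associated pointed cover.

  Let $G_m$ be the intersection of all open subgroups of index at most $m$.
  Since $\Gamma$ is finitely generated, the $G_m$ are open and normal, and they
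  form a basis of neighborhoods of $1$. They satisfy $\varphi(G_m) \subset G_m$,
  so that each $X_{G_m}$ is an equivariant cover. The \emph{contraction
    subgroup} is
  $$
  N := \{ \gamma \in G \,|\, \varphi^k(\gamma) \to 1 \text{ for } k \to \infty \}.
  $$
  It does not depend on the path, and does not change when $f$ is iterated. The
  contraction subgroup of $X_{G_m}$ is $N \cap G_m$.
\end{notation}

\subsection{Reid's decomposition}

\begin{lem}[\protect{cf.~\cite{Rei14}}]\label{lem:reid}
  The subgroup $N$ is closed and normal, and $G = N \rtimes D$ for a closed
  subgroup $D$ such that the following holds.
  \begin{enumerate}
  \item We have $\varphi^{k!} \to \mathrm{id}$ on $D$, and $\varphi(D) = D$.
  \item We have $\varphi^k \to 1$ uniformly on $N$, and $[N : \varphi(N)] = d$.
  \item If $K \subset G$ is a closed subgroup with $\varphi(K) \subset K$ and $K
    \cap N = 1$, then $K \subset D$.
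  \end{enumerate}
\end{lem}
\begin{proof}
  On each finite group $G/G_m$, the sequence $\varphi^{k!}$ is eventually
  constant and idempotent. It therefore converges uniformly to an idempotent
  endomorphism $\epsilon$ of $G$ that commutes with $\varphi$. Its kernel is
  $N$. Let $D$ be its image. Then (1) and (2) are clear, because $\varphi(G) =
  \varphi(N) D$. In (3), if $\gamma \in K$, then $\epsilon(\gamma) \in K$ and
  $\gamma\, \epsilon(\gamma)^{-1} \in K \cap N = 1$.
\end{proof}

\subsection{Absence of torsion}

The following proposition is the key to the paper. Its proof is in the spirit of
Smith theory. It uses that all covers in the tower defined by $f$ are the same
space.

\begin{prop}\label{prop:torsionfree}
  The group $N$ is torsion-free.
\end{prop}
\begin{proof}
  Fix a prime $p$ and set $H^j := \varinjlim_W H^j(X_W, \bF_p)$, where $W$ runs
  through the open subgroups of $G$.

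  \medskip
  \noindent\emph{Step 1.} We claim that every class in $H^j$ comes from a cover
  $X_{NG_m}$. Take a class which is defined on $X_{G_m}$, and set $W := NG_m$.
  Then $\varphi(W) \subset W$, and $\varphi^k(W) \subset G_m$ for large $k$ by
  Lemma~\ref{lem:reid}. The class therefore comes from the direct limit of
  \begin{equation}\label{eq:tower}
    H^j(X_W,\bF_p) \to H^j(X_{\varphi(W)},\bF_p) \to
    H^j(X_{\varphi^2(W)},\bF_p) \to \cdots
  \end{equation}
  For any open subgroup $W'$, the composition $X_{W'} \to X \xrightarrow{f} X$
  is the cover associated with $\varphi(W')$. This gives isomorphisms $X_{W'}
  \cong X_{\varphi(W')}$, compatible with inclusions of subgroups. They identify
  all arrows in \eqref{eq:tower} with a single endomorphism of $H^j(X_W,\bF_p)$.
  This space is finite-dimensional, so the images of the powers of the
  endomorphism stabilize. Hence the first term of \eqref{eq:tower} surjects onto
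  the direct limit, which shows the claim.

  \medskip
  \noindent\emph{Step 2.} Suppose that $N$ contains a subgroup $Q$ of order $p$.
  For large $m$, the group $Q$ acts freely on $X_{G_m}$, with quotient
  $X_{QG_m}$. The direct limit of the Cartan--Leray spectral sequences of these
  covers is a multiplicative spectral sequence
  $$
  E_2^{i,j} = H^i(Q, H^j) \;\Longrightarrow\;
  \varinjlim_m H^{i+j}(X_{QG_m}, \bF_p).
  $$
  Since $QG_m \subset NG_m$, Step~1 shows that the edge map from the abutment to
  $H^j$ is surjective. Thus $Q$ acts trivially on $H^j$, we have $E_2^{i,j} =
  H^i(Q,\bF_p) \otimes H^j$, and all differentials vanish on the column $i=0$.
  This column generates $E_2$ as a module over $H^*(Q,\bF_p)$, so the sequence
  degenerates. In particular, $E_\infty^{i,0} = H^i(Q,\bF_p) \neq 0$ for all
  $i$. But the abutment vanishes in degrees larger than $2n$, a contradiction.
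\end{proof}

\subsection{Linearity}

\begin{fact}[\protect{\cite[Thm.~B]{GW10}, \cite{Wan84}}]\label{fact:GW}
  Let $\tilde N$ be a totally disconnected, locally compact group with an
  automorphism whose powers converge pointwise to $1$. Then $\tilde N$ is the
  direct product of a torsion group and of groups $\mathbf N_p(\bQ_p)$, for
  finitely many primes $p$, where $\mathbf N_p$ is a unipotent algebraic group
  over $\bQ_p$.
\end{fact}

\begin{thm}\label{thm:linear}
  We have $N = \prod_p N_p$, a finite product, where $N_p$ is a compact open
  subgroup of a unipotent group $\mathbf N_p(\bQ_p)$. There exists a continuous
  homomorphism $\rho$ from $G$ to a finite product of groups
  $\mathrm{GL}_{r}(\bQ_p)$ which is injective on $N$.
\end{thm}
\begin{proof}
  Let $\tilde N$ be the direct limit of $N \xrightarrow{\varphi} N
  \xrightarrow{\varphi} \cdots$. It is a locally compact group that contains $N$
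  as a compact open subgroup, and $\varphi$ extends to an automorphism as in
  Fact~\ref{fact:GW}. By Proposition~\ref{prop:torsionfree}, it has no torsion.
  Compact subgroups of $\mathbf N_p(\bQ_p)$ are pro-$p$, so the first assertion
  follows.

  Each $N_p$ is normal in $G$. Conjugation gives a continuous action $\Ad$ of
  $G$ on the Lie algebra of $N_p$, and hence on $\mathbf N_p$. Since roots in
  $\mathbf N_p(\bQ_p)$ are unique, this action agrees with conjugation on all of
  $N_p$. Set
  $$
  \rho: N \rtimes D \to \prod_p \bigl(\mathbf N_p \rtimes
  \Aut(\Lie \mathbf N_p)\bigr)(\bQ_p), \qquad
  \nu\delta \mapsto (\nu, \Ad \delta).
  $$
  The factors on the right are linear algebraic groups.
\end{proof}

Embedding the fields $\bQ_p$ into $\bC$, we view $\rho|_\Gamma$ as a complex
linear representation. Let $\Lambda(X)$ denote the largest quotient of $\Gamma$
which is torsion-free and nilpotent of class at most two. It inherits the
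endomorphism $\varphi$.

\begin{cor}\label{cor:index}
  If $X$ is special, then after passing to an equivariant cover, the image of
  $\varphi$ in $\Lambda(X)$ has index $d$.
\end{cor}
\begin{proof}
  By Fact~\ref{fact:linear}(2), a subgroup of finite index in $\rho(\Gamma)$ is
  torsion-free and of class at most two. Replace $X$ by $X_{G_m}$ for large $m$,
  and restrict $\rho$. Then $\rho$ factors through the profinite completion
  $\hat\Lambda$ of $\Lambda(X)$, and is still injective on the contraction
  subgroup. The kernel $K$ of $G \to \hat\Lambda$ satisfies $\varphi(K) \subset
  K$ and $K \cap N = 1$. By Lemma~\ref{lem:reid}, $K \subset D \subset
  \varphi(G)$. The index in question is thus $[G : \varphi(G)K] = d$.
\end{proof}

\part*{The structure of self-covers}

\section{Self-covers of quasi-projective varieties}

\subsection{The universal torus torsor}

In this subsection $X$ is any smooth quasi-projective variety. Let $a: X \to A$
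be the restriction of the Albanese map of $\bar X$. Let $M$ be the group of
isomorphism classes of pairs $(L,\tau)$, where $L \in \Pic(A)$ and $\tau$ is a
trivialization of $a^*L$ on $X$.

Taking the divisor of $\tau$ on $\bar X$ maps $M$ to the group of divisors
supported on $\Delta$. The kernel is $\ker\bigl(\Pic(A) \to \Pic(\bar X)\bigr)$.
It injects into the N\'eron--Severi group of $A$, because $\Pic^0(A) =
\Pic^0(\bar X)$. So $M$ is a lattice. Pairs have no non-trivial automorphisms,
so their line bundles come with canonical isomorphisms $L_m \otimes L_{m'} \cong
L_{m+m'}$. Set
$$
T := \Hom(M,\bG_m) \quad \text{and} \quad
P := \Spec_A \bigoplus_{m \in M} L_m^{-1}.
$$
Then $P \to A$ is a $T$-torsor, and the trivializations define a lift $\alpha: X
\to P$ of $a$. A self-cover $f$ induces a morphism $f_A: A \to A$ and an
endomorphism $f^*$ of $M$. It therefore induces a morphism $g: P \to P$ with $g
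\circ \alpha = \alpha \circ f$, which covers $f_A$ and is equivariant for the
endomorphism $g_T$ of $T$ dual to $f^*$.

The next proposition says that $P$ is an algebraic model of Hain's second
Albanese manifold \cite{Hai87}.

\begin{prop}\label{prop:albanese}
  If the quasi-Albanese map of $X$ is dominant, then $\alpha$ induces an
  isomorphism $\Lambda(X) \cong \pi_1(P)$.
\end{prop}
\begin{proof}
  The group $\pi_1(P)$ is a central extension of $\pi_1(A)$ by $\pi_1(T)$. It is
  torsion-free, of class at most two, and of Hirsch rank $2\dim A + \rank M$. It
  suffices to show that $\Lambda(X) \to \pi_1(P)$ is surjective and that the
  ranks agree.

  \medskip
  \noindent\emph{Step 1: Surjectivity.} The image $\Lambda'$ surjects onto
  $\pi_1(A)$. If $\Lambda' \neq \pi_1(P)$, then $\Lambda' \cap \pi_1(T)$ lies in
  a proper subgroup $Y \subset \pi_1(T)$ of finite index. Let $P_1 \to P$ be the
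  cover associated with $\Lambda' Y$. It is a torsor over $A$ under the torus
  $T_1$ with $\pi_1(T_1) = Y$, and $\alpha$ lifts to $P_1$. Every character of
  $T_1$ then defines a pair $(L,\tau)$. We obtain a retraction of the character
  lattice of $T_1$ onto its proper sublattice $M$ of finite index. This is
  impossible.

  \medskip
  \noindent\emph{Step 2: Ranks.} By \cite{Sul75}, the rank of $\Lambda(X)$ is
  $b_1(X) + \dim K$, where $K$ is the kernel of the cup product $\wedge^2
  H^1(X,\bQ) \to H^2(X,\bQ)$. Let $M^0 \subset M$ be the subgroup where $c_1(L)
  = 0$. The divisor map identifies $M^0 \otimes \bQ$ with the homologically
  trivial $\bQ$-divisors supported on $\Delta$. Hence $b_1(X) = 2 \dim A + \rank
  M^0$.

  The space $K$ is a mixed Hodge substructure of $\wedge^2 H^1(X,\bQ)$. The
  piece $F^2$ of the latter consists of the invariant $2$-forms on the
  quasi-Albanese variety. By dominance, these pull back injectively to
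  logarithmic forms on $X$, and logarithmic forms inject into $H^2(X,\bC)$,
  \cite{Del71}. So $F^2K = 0$. Every Hodge type $(p,q)$ that occurs in $\wedge^2
  H^1$ is either $(1,1)$, or has $p=2$ or $q=2$. By Hodge symmetry, $K$ is pure
  of type $(1,1)$. In particular, it lies in $\wedge^2 H^1(A,\bQ) = H^2(A,\bQ)$
  and is spanned by classes of line bundles $L$ on $A$.

  For such an $L$, the class of $a^*L$ on $\bar X$ is a rational combination of
  components of $\Delta$. After passing to a multiple and twisting by
  $\Pic^0(A)$, the bundle $a^*L$ is trivial on $X$. Conversely, $c_1(L_m) \in K$
  for all $m \in M$. Thus $\dim K = \rank M/M^0$, and the ranks agree.
\end{proof}

\subsection{Self-covers of special varieties}

\begin{prop}\label{prop:special}
  Under the Assumption~\ref{ass:main}, suppose that $X$ is special. After
  passing to an equivariant cover, there exist a torus torsor $P'$ over an
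  abelian variety, an isogeny $g'$ of $P'$, and a dominant morphism $\pi: X \to
  P'$ such that $\pi \circ f = g' \circ \pi$ and $f$ is the base change of $g'$
  under $\pi$.
\end{prop}
\begin{proof}
  Pass to the cover of Corollary~\ref{cor:index}, which is again special. By
  Fact~\ref{fact:linear}(3) and Proposition~\ref{prop:albanese}, the morphism
  $g: P \to P$ acts on $\pi_1(P) = \Lambda(X)$ with image of index $d$. An
  endomorphism of a finitely generated torsion-free nilpotent group whose image
  has finite index is injective. It follows that $g_T$ and $f_A$ are finite, and
  that $g$ is an isogeny of degree $d$.

  Let $\chi_1\chi_2$ be the characteristic polynomial of $f^*$ on $M$, and set
  $M' := \ker \chi_2(f^*)$. Let $T'$ be the quotient of $T$ with character
  lattice $M'$. Let $P \to P'$ be the corresponding quotient, and $\pi: X \to
  P'$ the induced map. Since $f^*$ is bijective on $M/M'$, the isogeny $g$
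  descends to an isogeny $g'$ of $P'$ of the same degree $d$. The isogeny
  $g'_{T'}$ is unit-free.

  The map $\pi_1(X) \to \pi_1(P')$ is surjective, so the base change
  $X \times_{\pi,P',g'} P'$ is a connected cover of $X$ of degree $d$. The
  morphism $(f,\pi): X \to X \times_{P'} P'$ is a map between two connected
  covers of the same degree, hence an isomorphism.

  This implies $(g')^{-1}(\pi(X)) = \pi(X)$. Thus $\pi(X)$ is stable under the
  kernels of all powers of $g'_{T'}$. By Lemma~\ref{lem:dense}, its closure is
  $T'$-stable. Since $X \to A$ is dominant, so is $\pi$.
\end{proof}

\subsection{Proof of Theorem~\ref*{thm:A}}\label{sec:proofA}

An \'etale map preserves both the smooth and the singular locus, so we may assume
that $X$ is smooth. Apply Proposition~\ref{prop:core}. A very general fiber of
$X^\circ \to C^\circ$ is special, and Proposition~\ref{prop:special} applies to
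it.

All data are defined over a countable field. Under a suitable isomorphism
$\overline{\bC(C)} \cong \bC$, the geometric generic fiber with its endomorphism
is therefore isomorphic to a very general fiber. The conclusion of
Proposition~\ref{prop:special} is algebraic, so it holds for the geometric
generic fiber, and then over a finite extension of $\bC(C)$. After shrinking
$C^\circ$, it spreads out over a connected finite \'etale cover $S \to C^\circ$.
This gives $X' \to X^\circ \times_{C^\circ} S$ and the required diagram.

If $f$ has a Zariski dense orbit, then so does every iterate, and $C$ is a
point. In this case Proposition~\ref{prop:special} applies to $X$ itself. \qed

\subsection{Proof of Corollary~\ref*{cor:orbifold}}\label{sec:orbifolds}

In case (1), the group $\pi_1(X)$ is finitely generated, and we may use
Notation~\ref{not:G}. The images of the stabilizers in $G$ form finitely many
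conjugacy classes of finite subgroups. Choose $G_m$ which meets them trivially,
and replace $X$ by $X_{G_m}$. Then all stabilizers act trivially on the fibers
of all finite \'etale covers, so that these covers are pulled back from the
coarse space, \cite{Noo04}. In particular, $f$ is the base change of a
self-cover of the coarse space. It thus restricts to a self-cover of the open
set where the stabilizers are trivial, and Theorem~\ref{thm:A} applies.

In case (2), $f$ is \'etale over $X_{\rm reg}$ by purity, and $f^{-1}(X_{\rm
  reg})$ is an open subset of $X_{\rm reg}$ whose complement has codimension at
least two. So $f$ induces an endomorphism of the profinite completion $G$ of
$\pi_1(X_{\rm reg})$, and lifts to the normalization $X_m$ of $X$ in the cover
associated with $G_m$. By \cite[Thm.~1.5]{GKP16}, for large $m$ every finite
cover of $X_m$ that is \'etale in codimension one is \'etale. The lift is
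therefore a self-cover, and Theorem~\ref{thm:A} applies. \qed

\section{\'Etale endomorphisms of projective manifolds}\label{sec:projective}

This section contains the proof of Theorem~\ref{thm:B}. We keep the
Assumption~\ref{ass:main}, suppose that $X$ is projective, and replace $f$ by
iterates and $X$ by equivariant covers whenever convenient.

\subsection{The map to an abelian scheme}

The main point is that the relevant part of the relative Albanese variety of the
core does not degenerate.

\begin{prop}\label{prop:abelian}
  After passing to an iterate and an equivariant cover, there exist a fibration
  $X \to S$ onto a normal projective variety, an abelian scheme $A \to S$ which
  is not isotrivial on any curve, a unit-free isogeny $\psi$ of $A$, and an
  $S$-morphism $\pi: X \to A$ such that $\pi \circ f = \psi \circ \pi$ and $f$
  is the base change of $\psi$ under $\pi$.
\end{prop}

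\begin{proof}
  A compact subgroup of $\mathrm{GL}_r(\bQ_p)$ has a torsion-free open subgroup.
  Passing to some $X_{G_m}$, we may therefore assume that the image of the
  action $\Ad$ of $G$ on the Lie algebras of the $N_p$ is torsion-free. Now
  apply Proposition~\ref{prop:core}. Let $F$ be a very general fiber of $X^\circ
  \to C^\circ$, and choose base point and path in $F$. Write $G_F = N_F \rtimes
  D_F$ for the profinite fundamental group of $F$, and $i: G_F \to G$ for the
  natural map. It commutes with $\varphi$, so it maps $N_F$ to $N$ and $D_F$ to
  $D$.

  \medskip
  \noindent\emph{Step 1: The homology of the fiber.} Since $f^{-k}(F) = F$ is
  connected, the map $G_F/\varphi^k(G_F) \to G/\varphi^k(G)$ is surjective. Both
  sets have $d^k$ elements, and the map can be written as $N_F/\varphi^k(N_F)
  \to N/\varphi^k(N)$. In the limit we find that $i: N_F \to N$ is an
  isomorphism.

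  By Fact~\ref{fact:linear}(1), the group $\rho(i(G_F))$ has an open abelian
  subgroup. Since $\rho$ is injective on $N$, an open subgroup of $G_F$
  centralizes an open subgroup of $N$. So $\Ad(i(G_F))$ is finite, and hence
  trivial. This means that $N$ is abelian and $G_F = N_F \times D_F$. Set $H :=
  H_1(F,\bZ)/\text{torsion}$. As $N$ is torsion-free, we obtain
  $$
  H \otimes \hat\bZ = N \times D',
  $$
  where $D'$ is a quotient of $D_F$. Two consequences follow. First, $|\det
  (f_*|_H)| = d$. Secondly, $\varphi^{k!} \to \mathrm{id}$ on $D'$, so that
  $\varphi$ is surjective on the closure of $H \cap D'$. Therefore $f_*$ maps
  the lattice $H \cap D'$ onto itself, and
  \begin{equation}\label{eq:unitpart}
    H \cap D' \subset H_1 := \ker \chi_1(f_*).
  \end{equation}
  Set $V := H/H_1$. The endomorphism $\psi$ of $V$ induced by $f_*$ is
  unit-free, and $|\det \psi| = d$.

  \medskip
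  \noindent\emph{Step 2: Monodromy.} The group $\pi_1(X^\circ)$ acts on
  $\pi_1(F)$, compatibly with conjugation. The induced action on $H$ commutes
  with $f_*$, so it descends to $V$. Let $\gamma$ be in the kernel of
  $\pi_1(X^\circ) \to \pi_1(X)$. Then $i(\gamma \cdot y) = i(y)$ for all $y \in
  G_F$. The projection $G_F \to N_F \cong N$ sends $y$ to the $N$-component of
  $i(y)$, so it is invariant under $\gamma$. Hence $(\gamma - 1)H \subset H \cap
  D'$. By \eqref{eq:unitpart}, $\gamma$ acts trivially on $V$. In other words,
  the monodromy of $V$ factors through $\pi_1(X)$.

  \medskip
  \noindent\emph{Step 3: The map over $C^\circ$.} Let $\sA \to C^\circ$ be the
  quotient of the relative Albanese scheme of $X^\circ \to C^\circ$ whose
  lattice is $V$. It is a projective abelian scheme, with an isogeny $\psi$ of
  degree $d$. For points $x,y$ in the same fiber, write $[y-x] \in \sA$ for the
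  class of their difference. Define
  $$
  \pi: X^\circ \to \sA, \qquad \pi(x) := [f(x) - x].
  $$
  Then $\pi \circ f = \psi \circ \pi$. On a fiber $F$, the image of $\pi_*:
  \pi_1(F) \to V$ is $(\psi-1)V$, which surjects onto $V/\psi V$. The base
  change of $\psi$ to $F$ is therefore connected of degree $d$, and $(f,\pi)$
  maps $F$ isomorphically onto it. So $f|_{X^\circ}$ is the base change of
  $\psi$.

  \medskip
  \noindent\emph{Step 4: Extension to $X$.} Let $C' \to C^\circ$ be the Galois
  cover associated with the monodromy of $V/3V$. By Step~2, the cover $X^\circ
  \times_{C^\circ} C'$ extends to a finite \'etale cover of $X$, and by
  normality $f \times \mathrm{id}$ extends to it. Replacing $X$ by this cover,
  we obtain a morphism $\mu: X^\circ \to \sM$ to a fine moduli space of
  polarized abelian varieties with level structure.

  Let $\mathbb B \subset X$ be any small ball. By Step~2, the restriction of
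  $\mu$ to $\mathbb B \cap X^\circ$ lifts to the Siegel space, a bounded convex
  domain. By Riemann's extension theorem and the maximum principle, the lift
  extends to $\mathbb B$. So $\mu$ extends to $X$. Let $X \to S \to \sM$ be its
  Stein factorization, and let $A \to S$ be the pull-back of the universal
  abelian scheme. The fibers of the core are contracted by $X \to S$, so $f$ is
  an $S$-morphism.

  The map $\pi_1(X^\circ) \to \pi_1(S)$ is surjective, so $\psi$ is an
  endomorphism of the local system of $A \to S$. It respects the Hodge
  structures on a dense set, hence everywhere. It thus defines an isogeny of
  $A$. Finally, $\pi$ is a rational section of the abelian scheme $A \times_S X$
  over the manifold $X$, and is therefore regular. The morphism $(f,\pi): X \to
  X \times_A A$ of \'etale covers of $X$ is an isomorphism over $X^\circ$, and
  hence everywhere.
\end{proof}

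\subsection{The action of the universal vector extension}

In the setup of Proposition~\ref{prop:abelian}, $f^k$ is the base change of
$\psi^k$ for every $k$. Consequently, $\sK := \bigcup_k \ker \psi^k$ acts on $X$
over $S$. Explicitly, for $\kappa \in \ker \psi^k$, the point $\kappa x$ is
characterized by
\begin{equation}\label{eq:deck}
  f^k(\kappa x) = f^k(x) \quad \text{and} \quad
  \pi(\kappa x) = \pi(x) + \kappa.
\end{equation}
We have $f \circ \kappa = \psi(\kappa) \circ f$. The action of $E$ will be
obtained by taking the Zariski closure of this action.

We recall three properties of $E$ in characteristic zero, \cite{MM74}. Over a
field, $E$ maps uniquely over $A$ to every extension of $A$ by a vector group.
There is no non-zero homomorphism from a fiber of $E$ to $\bG_a$. Torsion
sections of $A$ lift uniquely to torsion sections of $E$, so that we may view
$\sK$ inside $E$.

\begin{prop}\label{prop:action}
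  After replacing $A$ by an isogenous abelian scheme and passing to an iterate
  and an equivariant cover, $E$ acts on $X$ over $S$. The morphism $\pi$ is
  equivariant, $f$ is still the base change of $\psi$, and $f(e \cdot x) =
  \psi_E(e) \cdot f(x)$.
\end{prop}

\begin{proof}
  \emph{Step 1: The closure of $\sK$.} Let $\eta$ be the generic point of $S$,
  and $Y$ the geometric generic fiber of $X \to S$. The pull-back $f^*$ is
  bijective on $N^1(Y)_\bQ$. For every $k$, every class is therefore a pull-back
  under $f^k$, and is fixed by $\ker \psi^k$. So $\sK$ lies in the stabilizer
  $\Aut(Y,[L])$ of an ample class, which is an algebraic group of finite type,
  \cite{Lib78}.

  Let $B$ be the Zariski closure of $\sK$ in $\Aut(Y,[L]) \times A_{\bar\eta}$.
  It is a commutative algebraic group, defined over $\eta$. It acts faithfully
  on $X_\eta$, and $\pi$ is equivariant for the projection $\beta: B \to
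  A_\eta$. By Lemma~\ref{lem:dense}, $\beta$ is surjective.

  The pairs $(b,b')$ with $f \circ b = b' \circ f$ form a closed subgroup of $B
  \times B$. Its first projection is injective because $f$ is surjective, and
  its image contains $\sK$. The subgroup is therefore the graph of an
  endomorphism $\psi_B$ of $B$ which extends $\psi|_\sK$. Since $\psi(\sK) =
  \sK$, this endomorphism is surjective. It is then bijective on the finite
  group of components. Every element of $\sK$ is killed by a power of $\psi_B$,
  so $\sK$ lies in the identity component, and $B$ is connected.

  \medskip
  \noindent\emph{Step 2: The structure of $B$.} Let $B_u \subset \ker \beta$ be
  the unipotent radical, so that $\bar B := B/B_u$ is semi-abelian. As $\sK$ is
  dense, Lemma~\ref{lem:dense} shows that the isogeny of $\bar B$ induced by
  $\psi_B$ is unit-free.

  On the other hand, $\psi_B$ is injective on $\ker \beta$. Indeed, if
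  $\psi_B(b)$ and $\beta(b)$ vanish, then $f(by) = f(y)$ and $\pi(by) = \pi(y)$
  for all $y \in Y$, and so $by = y$. Hence $\psi_B$ induces automorphisms of
  $\ker\beta$, of $B_u$, and of the subgroup $\ker \beta / B_u$ of $\bar B$. A
  unit-free isogeny cannot restrict to an automorphism of a subgroup of positive
  dimension. So $\bar B \to A_\eta$ is an isogeny of abelian varieties.

  This isogeny corresponds to a monodromy-invariant sublattice of $V$. Since $S$
  is normal, it extends to an isogeny $A' \to A$ of abelian schemes over $S$,
  and $\psi$ lifts to a unit-free isogeny $\psi'$ of $A'$. The endomorphism
  $(f,\psi')$ of the \'etale cover $X \times_A A'$ is the base change of
  $\psi'$, and $B$ acts diagonally on the generic fiber of this cover. Replace
  $X$ by a connected component of the cover, $f$ by an iterate that preserves
  the component, and $A$ by $A'$.

  Now $B$ is an extension of $A_\eta$ by a vector group, and we obtain a
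  homomorphism $E_\eta \to B$ over $A_\eta$. It intertwines $\psi_E$ and
  $\psi_B$, because the difference is a homomorphism from $E_\eta$ to a vector
  group. Thus $E_\eta$ acts on $X_\eta$ with the required properties. By
  \eqref{eq:deck}, this action extends the action of $\sK$.

  \medskip
  \noindent\emph{Step 3: Extension over $S$.} The action is a rational map $\nu:
  E \times_S X \dasharrow X$. Its source is smooth and its target is projective,
  so the indeterminacy locus $I$ has codimension at least two. For an \'etale
  local section $\kappa$ of $\sK$ we have $\nu(e + \kappa, x) = \kappa\,
  \nu(e,x)$, and $\kappa$ acts regularly on $X$. So $I$ is invariant under
  translation by $\sK$ in the first factor.

  For every $s \in S$, the group $\sK_s$ is Zariski dense in $E_s$. Indeed, its
  closure surjects onto $A_s$ by Lemma~\ref{lem:dense}. The quotient of $E_s$ by
  this closure is then a vector group, and must vanish. It follows that $I = E
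  \times_S I_0$ for a closed set $I_0 \subset X$ of codimension at least two.
  Differentiating $\nu$ along the zero section gives a bundle map $\theta:
  \Lie(E) \times_S X \to T_X$ over $X \setminus I_0$. It extends to $X$ by
  Hartogs' theorem.

  Let $v_1, \ldots, v_r$ be a local holomorphic frame of $\Lie(E)$ on $S$. The
  vector fields $\theta(v_j)$ annihilate functions pulled back from $S$. Their
  linear combinations are complete, because $X \to S$ is proper. The time-one
  flow of $\sum t_j \theta(v_j)$ depends holomorphically on $(t,x)$, and over a
  dense open subset of $S$ it equals $\nu\bigl(\exp(\sum t_j v_j), x\bigr)$. The
  exponential map $\Lie(E) \to E$ is a surjective local biholomorphism. Hence
  $\nu$ extends holomorphically everywhere, and is a morphism. All required
  identities hold by density.
\end{proof}

\subsection{Proof of Theorem~\ref*{thm:B}}

In the setup of Proposition~\ref{prop:action}, let $Z \subset X$ be the
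scheme-theoretic preimage of the zero section of $A$. It is stable under $U$.
The map $(e,z) \mapsto (e \cdot z, e)$ identifies $E \times_S Z$ with $X
\times_A E$, which is a $U$-torsor over $X$. Therefore $X \cong (E \times_S
Z)/U$. The torsor is smooth and connected, and $E \to S$ is smooth and
surjective. So $Z$ is a connected projective manifold that surjects onto $S$.

Since $f$ is the base change of $\psi$, it restricts to an automorphism $h$ of
$Z$. The identity $f(e \cdot z) = \psi_E(e) \cdot h(z)$ gives both the
compatibility of $h$ with $U$ and Formula~\eqref{eq:normalform}.

Conversely, let data as in Theorem~\ref{thm:B} be given. The torsor $E \to A$ is
Zariski locally trivial. The quotient $X = (E \times_S Z)/U$ is thus locally
over $A$ isomorphic to $A \times_S Z$, and is smooth and complete.
Formula~\eqref{eq:normalform} defines a morphism $f$ that covers $\psi$. In such
local trivializations, the induced map $X \to X \times_A A$ is the composition
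of $h$ with the action of a section of $U$. It is therefore an isomorphism, and
$f$ is \'etale of degree $\deg \psi$. \qed

\section{Consequences and examples}\label{sec:examples}

\subsection{Proofs of the corollaries}

We use the notation of Theorem~\ref{thm:B}. If $\deg f \geq 2$, the relative
dimension $r$ of $A \to S$ is positive.

\begin{proof}[Proof of Corollary~\ref{cor:deform}]
  For $t \in \bC$, let $u \in U$ act on $Z$ as $tu$. The quotients $X_t = (E
  \times_S Z)/U$ form a smooth proper family with $X_1 = X$ and $X_0 = A
  \times_S Z$. If $U$ acts non-trivially, its general orbits are affine spaces
  of positive dimension, and $X$ is uniruled. If it acts trivially, then $X =
  X_0$.
\end{proof}

\begin{rem}
  A surjective endomorphism of a non-uniruled projective manifold is always
  \'etale, \cite[Cor.~4.2]{AKP}. For these manifolds, Theorem~\ref{thm:B}
  therefore covers all surjective endomorphisms. In dimension three one recovers
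  the abelian scheme structure found in \cite{Fu02, FN07}.
\end{rem}

\begin{proof}[Proof of Corollary~\ref{cor:threefolds}]
  We have $\dim Z = 3-r$, and $r \neq 3$ because $X$ is uniruled. If $r = 1$,
  then $S$ is a point, since elliptic schemes over complete curves are
  isotrivial. The rational curves of $X$ lie in the fibers of $X \to A$, and we
  are in case (2).

  Let $r=2$. If $S$ were a curve, then $Z \to S$ would be finite, $U$ would act
  trivially, and $X = A \times_S Z$. Uniruledness would force $Z = \bP_1$, over
  which every abelian scheme is constant. This contradicts the choice of $S$. So
  $S$ is a point and $Z = \bP_1$. The image of $U$ in $\Aut(\bP_1)$ lies in a
  subgroup $\bG_a$, and we are in case (1).
\end{proof}

\subsection{Examples}

The following well-known examples show that the vector group, the torus torsor
and the base $S$ are all needed. Throughout, $m \geq 2$ is an integer.

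\begin{ex}\label{ex:atiyah}
  Let $A$ be an elliptic curve, and let $U = \bG_a$ act on $Z = \bP_1$ by
  translations. Take $\psi = [m]$ and $h(z) = mz$. Then $X = \bP(\sE)$, where
  $\sE$ is the non-split extension of $\sO_A$ by $\sO_A$. This surface has an
  \'etale endomorphism of degree $m^2$. None of its finite \'etale covers has an
  elliptic fibration.
\end{ex}

\begin{ex}
  Let $L$ be a symmetric ample line bundle on an abelian variety $A$, and let
  $P$ be the complement of the zero section. An isomorphism $L^{\otimes m^2}
  \cong [m]^*L$ defines an isogeny of $P$ of degree $m^{2\dim A + 2}$. The
  quasi-Albanese variety of $P$ is $A$, and $[m]$ has smaller degree. One
  therefore cannot replace $P$ by a semi-abelian variety in
  Theorem~\ref{thm:A}.
\end{ex}

\begin{ex}
  Let $X$ be the universal abelian surface over a compact Shimura curve with
  level structure, and $f = [m]$. The monodromy acts on $N = \prod_{p|m}
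  \bZ_p^4$ with infinite image. High iterates of $f$ are not Galois, and this
  remains so on every equivariant cover.
\end{ex}

\begin{rem}
  We do not know whether one can take $X^\circ = X$ in Theorem~\ref{thm:A} for
  every smooth open variety. It is possible if $X$ is special, by
  Proposition~\ref{prop:special}, and if $X$ is projective, by
  Theorem~\ref{thm:B}.
\end{rem}

\end{document}
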